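\documentclass[11pt]{amsart}
\usepackage{amssymb,amsfonts}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper,twoside=false,vmargin={2cm,3cm},includehead]{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\E}{\mathbb{E}}
\newcommand{\lE}{\mathbb{E}^{\log}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\N}{\mathbb{N}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CN}{\mathcal{N}}
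\newcommand{\CK}{\mathcal{K}_{\mathrm{rat}}}
\newcommand{\bmu}{{\boldsymbol{\mu}}}
\newcommand{\blambda}{{\boldsymbol{\lambda}}}
\newcommand{\umu}{\underline{\mu}}
\newcommand{\ux}{\underline{x}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\e}{\mathrm{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Ergodic weights without multiplicativity]{The logarithmic Sarnak conjecture for ergodic weights without multiplicativity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Frantzikinakis and Host proved that the M\"obius function is logarithmically orthogonal to every zero entropy system with countably many ergodic measures. We show that this is a case of a theorem about arbitrary bounded sequences on arbitrary intervals: once periodic biases are excluded, almost every dilate $(a(dn))_n$ of a bounded sequence is orthogonal to all orbits of the system. The systems with this property are exactly the zero entropy systems whose eigenvalues form a Lebesgue null set. For totally ergodic weights of mean zero no hypothesis on the sequence is needed. This gives estimates for multiplicative functions on the dilates of every short interval, an inequality of large sieve type, and the fact that all such weights satisfy an averaged form of K\'atai's criterion. An example built from the horocycle flow shows that in this generality logarithmic averages cannot be replaced by ordinary ones.
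\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Main results related to the Sarnak conjecture}
Let $\bmu$ and $\blambda$ be the M\"obius and the Liouville function. Sarnak~\cite{Sa} conjectured that $\bmu$ is orthogonal to every sequence $(g(R^ny))$ produced by a topological dynamical system\footnote{A homeomorphism $R$ of a compact metric space $Y$.} of zero entropy. Our starting point is the following result.

\begin{theorem*}[{Frantzikinakis and Host \cite[Theorem 1.1]{FH}}]
If $(Y,R)$ has zero topological entropy and at most countably many ergodic invariant measures, then for all $g\in C(Y)$ and $y\in Y$
\begin{equation}\label{E:FH}
\lim_{N\to\infty}\frac1{\log N}\sum_{n=1}^N\frac{g(R^ny)\,\bmu(n)}{n}=0,
\end{equation}
and the same holds for $\blambda$.
\end{theorem*}

All the dilates $(\blambda(dn))_n$ are equal to $\blambda$ up to sign, so one may read \eqref{E:FH} as a statement about the typical dilate of $\blambda$. We show that, read in this way, it needs neither multiplicativity nor an initial interval $[1,N]$. We also find the exact class of systems for which the general statement holds.

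Let $\Spec(Y,R)$ be the set of $\alpha\in\T$ such that $\e^{2\pi i\alpha}$ is an eigenvalue of $(Y,\nu,R)$ for some ergodic invariant measure $\nu$. We call $(Y,R)$ \emph{admissible} if it has zero topological entropy and $\Spec(Y,R)$ has Lebesgue measure zero. The systems in the theorem above are admissible, since for them $\Spec(Y,R)$ is countable.

Given a real interval $I=(x,x+H]$ and integers $1\le D\le D'\le H$, we call
$$
\Lambda=\Lambda(I,D,D'):=\{(d,n)\in\N\times\Z\colon D\le d\le D',\ dn\in I\}
$$
a \emph{range}. There is no restriction on $x$. Each $d$ occurs $H/d+O(1)$ times, so the dilations carry logarithmic weights, and
\begin{equation}\label{E:size}
|\Lambda|=H\log(D'/D)+O(H).
\end{equation}
Let $\D$ be the closed unit disc. For $a\colon\Z\to\D$ and $g\in C(Y)$ we put
$$
\CC_\Lambda(a,g):=\frac1{|\Lambda|}\sum_{D\le d\le D'}\ \max_{y\in Y}\Big|\sum_{n\colon dn\in I}a(dn)\,g(R^ny)\Big|.
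$$
A sequence of ranges $\Lambda_k=\Lambda(I_k,D_k,D'_k)$ is \emph{wide} if $D_k'/D_k\to\infty$. Since periodic weights are allowed, periodic biases have to be excluded. We say that the sequences $a_k\colon\Z\to\D$ are \emph{aperiodic along} $(\Lambda_k)$ if
\begin{equation}\label{E:aper}
\inf_{L\in\N}\ \limsup_{k\to\infty}\ \frac1{|\Lambda_k|}\sum_{(d,n)\in\Lambda_k}\Big|\frac1L\sum_{j=1}^La_k(d(n+j))\,\e^{2\pi ij\alpha}\Big|=0\quad\text{for every }\alpha\in\Q.
\end{equation}

\begin{theorem}\label{T:main}
For a topological dynamical system $(Y,R)$ the following are equivalent:
\begin{enumerate}
\item $(Y,R)$ is admissible.
\item For every $g\in C(Y)$, every wide sequence of ranges $(\Lambda_k)$, and all $a_k\colon\Z\to\D$ that are aperiodic along $(\Lambda_k)$, we have $\CC_{\Lambda_k}(a_k,g)\to0$.
\end{enumerate}
\end{theorem}

For $a_k=\blambda$ and $\Lambda_k=\Lambda((0,k],1,k)$, condition \eqref{E:aper} is known from work of Matom\"aki, Radziwi{\l}{\l}, and Tao \cite{MR,MRT}. So the theorem of Frantzikinakis and Host is contained in a special case of Theorem~\ref{T:main}:

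\begin{corollary}\label{C:Sarnak}
Let $(Y,R)$ be admissible and $g\in C(Y)$. Then
$$
\sum_{d\le N}\max_{y\in Y}\Big|\sum_{n\le N/d}\bmu(n)\,g(R^ny)\Big|=o(N\log N),
$$
and \eqref{E:FH} holds uniformly in $y$. The same is true for $\blambda$.
\end{corollary}

The periodic obstruction can instead be removed on the side of the weight. Call $g\in C(Y)$ \emph{aperiodic} if, for every ergodic invariant measure $\nu$, it is orthogonal in $L^2(\nu)$ to all eigenfunctions whose eigenvalue is a root of unity. For example, if the system is uniquely ergodic and totally ergodic, this just says that $g$ has mean zero. For such weights nothing at all is required of the sequences.

\begin{theorem}\label{T:uniform}
Let $(Y,R)$ be admissible, $g\in C(Y)$ be aperiodic, $h_1,\dots,h_\ell\in\Z$, and $\eps>0$. There exists $C>1$ such that for every interval $I=(x,x+H]$, all positive integers $D,D'$ with $CD\le D'\le H$, and all sequences $a_1,\dots,a_\ell\colon\Z\to\D$, we have
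$$
\sum_{D\le d\le D'}\ \max_{y\in Y}\Big|\sum_{n\colon dn\in I}g(R^ny)\prod_{j=1}^\ell a_j(d(n+h_j))\Big|\le\eps H\log(D'/D).
$$
\end{theorem}

\begin{remark}
Take $\ell=1$, $h_1=0$, and $\Lambda=\Lambda((0,N],1,N)$, and optimize over $a_1$. We get that every Dirichlet convolution of the weight with a bounded sequence exhibits cancellation: uniformly in $y\in Y$ and $c\colon\N\to\D$,
$$
\sum_{m\le N}\Big|\sum_{dn=m}c(d)\,g(R^ny)\Big|=o(N\log N).
$$
\end{remark}

The uniformity in Theorem~\ref{T:uniform} gives information about $\bmu$ and $\blambda$ on very thin sets of integers. In the next two statements, $x$ may be arbitrarily large compared with $H$, and $Q$ arbitrarily large compared with $N$.

\begin{corollary}\label{C:interval}
Let $(Y,R)$ be admissible, $g\in C(Y)$ be aperiodic, and $h_1,\dots,h_\ell$ be non-negative integers. Then, as $H\to\infty$,
$$
\sum_{d\le H}\ \max_{y\in Y}\Big|\sum_{x/d<n\le(x+H)/d}g(R^ny)\prod_{j=1}^\ell f_j(n+h_j)\Big|=o(H\log H)
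$$
uniformly in $x\ge0$ and in the multiplicative functions $f_1,\dots,f_\ell\colon\N\to\D$.
\end{corollary}

\begin{corollary}\label{C:modulus}
Let $(Y,R)$ be admissible and $g\in C(Y)$ be aperiodic. Then
$$
\lim_{N\to\infty}\ \sup_{Q\text{ prime}}\ \frac1Q\sum_{b=0}^{Q-1}\max_{y\in Y}\Big|\frac1{\log N}\sum_{n=1}^N\frac{g(R^ny)\,\blambda(Qn+b)}{n}\Big|=0.
$$
\end{corollary}

There is also a version for prime dilations, in which one may choose the residue classes freely, as in the large sieve.

\begin{theorem}\label{T:primes}
Let $(Y,R)$ be admissible, $g\in C(Y)$ be aperiodic, and $\eps>0$. If $P$ is large enough, then for every interval $I$ of length $H\ge5^P$ and every $a\colon\Z\to\D$ we have
$$
\sum_{p\le P}\ \max_{r\in\Z}\ \max_{y\in Y}\Big|\sum_{n\colon pn+r\in I}a(pn+r)\,g(R^ny)\Big|\le\eps H\log\log P.
$$
\end{theorem}

Its dual form concerns the weight alone. The logarithmic averages $\lE$ are defined in Section~\ref{SS:notation}.

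\begin{corollary}\label{C:Katai}
Let $(Y,R)$ be admissible and $g\in C(Y)$ be aperiodic. Then
$$
\lim_{P\to\infty}\ \limsup_{N\to\infty}\ \sup_{y\in Y,\ b\colon\N\to\D}\ \lE_{p\le P}\big|\lE_{n\in[N]}\,b(n)\,g(R^{pn}y)\big|=0.
$$
\end{corollary}

\begin{remarks}
$\bullet$ With $b(n)=\overline{g(R^{qn}y)}$, this says that the prime dilates of the weight are nearly orthogonal to each other on average. This is a logarithmically averaged form of the hypothesis in the criterion of K\'atai \cite{Ka} and Bourgain, Sarnak, and Ziegler \cite{BSZ}.

$\bullet$ By the Tur\'an--Kubilius inequality, a bounded sequence $f$ satisfies $\lE_{n\in[N]}f(n)=\lE_{p\le P}\lE_{n\in[N]}f(pn)+o(1)$ as $N\to\infty$ and then $P\to\infty$. Hence $\lE_{n\in[N]}b(n)g(R^ny)\to0$ whenever $b$ is bounded and $b(dn)-b(n)\to0$ for every $d\in\N$.
\end{remarks}

It is natural to ask for all this with ordinary averages, that is, with $d$ in a single range $[D,2D]$. This is false.

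\begin{theorem}\label{T:Cesaro}
There exist a uniquely ergodic zero entropy system $(Y,R)$ whose invariant measure is mixing, a function $g\in C(Y)$ of mean zero, a point $y\in Y$, and a sequence $b\colon\Z\to[-1,1]$ such that:
\begin{enumerate}
\item $b(dn)-b(n)\to0$ as $n\to\infty$ for every $d\in\N$;
\item the averages $\frac1N\sum_{n=1}^Nb(n)\,g(R^ny)$ do not converge to $0$;
\item for some $c_0>0$ and every $D\in\N$, there are arbitrarily long intervals $I$ with $\CC_{\Lambda(I,D,2D)}(b,g)\ge c_0$.
\end{enumerate}
\end{theorem}

\subsection{Proof strategy and a key structural result}
The Furstenberg system of a general bounded sequence can be any measure preserving system, so it is of no use here. We consider instead the limiting distribution of the sequence $(a_k(d(n+j)))_{j\in\Z}$ when $(d,n)$ is chosen uniformly in $\Lambda_k$. We call the resulting shift a \emph{dilation system} (Definition~\ref{D:dilation}). These systems turn out to have the structure found in \cite[Theorem 1.6]{FH} for $\bmu$ and $\blambda$, whatever the sequences are.

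\begin{theorem}[Structural result]\label{T:structure}
Every dilation system is a factor of a system with the following properties:
\begin{enumerate}
\item almost every ergodic component is isomorphic to the direct product of an infinite-step nilsystem and a Bernoulli system;
\item for every Lebesgue null set $E\subset\T$ of irrationals, almost every ergodic component has no eigenvalue $\e^{2\pi i\alpha}$ with $\alpha\in E$.
\end{enumerate}
\end{theorem}

What replaces multiplicativity is the equality $d\cdot pn=pd\cdot n$, which turns the condition $p\mid n$ into the condition $p\mid d$. For most primes the first condition can be dropped by Tao's entropy decrement argument, and the second by Bessel's inequality. It follows that a dilation system is equal to the average of its own prime dilates. It is therefore a factor of its system of arithmetic progressions with prime steps, in the sense of \cite{FH}, and property (i) follows from the structure theory developed there. For property (ii) we use that the eigenvalues of the orbit closures in a nilsystem vary analytically. A joining argument then gives Theorem~\ref{T:uniform} and one direction of Theorem~\ref{T:main}. The other direction uses random sequences.

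\subsection{Comparison with existing results}
The theorem of Frantzikinakis and Host has been extended in two ways. First, they treated general bounded multiplicative functions in \cite{FH2}, and showed in particular that products of their shifts are logarithmically orthogonal to totally ergodic zero entropy weights of mean zero. This is the closest predecessor of Corollary~\ref{C:interval}, and corresponds to $x=0$.

Second, the class of systems has been enlarged. Huang, Tan, and Xu \cite{HTX} proved \eqref{E:FH} for zero entropy systems with almost countable spectrum. Aaronson, Danilenko, Ku{\l}aga-Przymus, and Lema\'nczyk \cite{ADKL} showed that this condition means that $\Spec(Y,R)$ is countable, and refined the conclusion. They also treated systems whose ergodic measures have discrete spectrum inside a proper Borel subgroup of $\T$. Null sets of frequencies appear in the work of Kanigowski, Lema\'nczyk, Richter, and Ter\"av\"ainen \cite{KLRT}, who proved logarithmic local Fourier uniformity of $\blambda$ over closed null sets. For the passage from \eqref{E:FH} to ordinary averages at almost all scales see \cite{GLR}.

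These results concern multiplicative functions averaged over initial intervals, or over almost all short intervals. Theorems~\ref{T:main}, \ref{T:uniform}, and \ref{T:primes} have neither restriction, and to our knowledge they are new already for uniquely ergodic systems. The conjectures of Sarnak and Chowla are insensitive to the values of $\bmu$ on a set of density zero, so they do not address the situation of Corollaries~\ref{C:interval} and \ref{C:modulus}.

Much of our method is borrowed. The ergodic structure theory and the disjointness theorem of \cite{FH} are used as black boxes. The entropy decrement argument is due to Tao \cite{T1}. Its use for general sequences is in \cite[Theorem 3.5]{FH}, and the version in our appendix is modeled on that of Tao and Ter\"av\"ainen \cite{TT}. The idea of gaining invariance by averaging over dilations goes back to the strongly stationary processes of Furstenberg and Katznelson \cite{FK}, and a related idea is used for the Erd\H{o}s discrepancy problem in \cite{T2}. The spectrum of non-ergodic nilsystems is studied by Hern\'andez \cite{He}; we give a direct proof of the one fact of this kind that we need (Lemma~\ref{L:nil}).

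\subsection{Further comments and a problem}
We do not prove \eqref{E:FH} for all zero entropy systems. The map $(s,t)\mapsto(s,t+s)$ on $\T^2$ is not admissible, so by Theorem~\ref{T:main} a proof of the estimate in Corollary~\ref{C:Sarnak} for it has to use more about $\blambda$ than \eqref{E:aper}. Similarly, while two-point correlations of multiplicative functions have recently been treated with ordinary averages \cite{OAI}, Theorem~\ref{T:Cesaro} shows that asymptotic invariance under each fixed dilation does not suffice to handle ergodic weights with such averages.

Our proofs use compactness and give no rates. The class of systems in Theorem~\ref{T:main} is optimal, and the dilations there may be as large as the length of the interval. In Theorem~\ref{T:primes}, on the other hand, we do not know the correct range.

\begin{problem}
Does Theorem~\ref{T:primes} hold with $H\ge P$ in place of $H\ge5^P$?
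\end{problem}

\subsection{Notation and conventions}\label{SS:notation}
We write $\T=\R/\Z$, $\e(t)=\e^{2\pi it}$, and $[N]=\{1,\dots,N\}$. The unit circle is $\mathbb S$, the profinite completion of $\Z$ is $\wh\Z$, and the set of primes is $\P$. The letter $p$ always denotes a prime. The average over a finite set $A$ is $\E_{n\in A}$, and $\E_{n\in\N}$ and $\E_{p\in\P}$ are the limits of the averages over $[N]$ and $\P\cap[N]$. We put
$$
s_P:=\sum_{p\le P}\frac1p,\qquad \lE_{p\le P}f(p):=\frac1{s_P}\sum_{p\le P}\frac{f(p)}p,\qquad
\lE_{n\in[N]}f(n):=\frac{\sum_{n\le N}f(n)/n}{\sum_{n\le N}1/n},
$$
and recall that $s_P=\log\log P+O(1)$. Limits of measures are weak-star limits. In the proofs we assume, as we may, that $|g|\le1$.

\section{Background in ergodic theory}\label{S:back}
We state here the results that we quote. General facts about entropy, joinings, and ergodic decompositions can be found in \cite{G}.

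\subsubsection*{Systems and eigenvalues}
A \emph{system} $(X,\mu,T)$ is an invertible measure preserving transformation of a Lebesgue probability space, and $T^nf:=f\circ T^n$. An eigenvalue $\e(\alpha)$ is called rational or irrational according as $\alpha$ is. The closed span $\CK(\mu)$ of the eigenfunctions with rational eigenvalue is the $L^2$-space of a factor. By the mean ergodic theorem, $\E_{j\in[L]}\e(j\alpha)T^jf$ converges in $L^2(\mu)$ to the projection $\Pi_\alpha f$ of $f$ on the eigenspace of $\e(-\alpha)$. Thus
\begin{equation}\label{E:Krat}
f\perp\CK(\mu)\iff\lim_{L\to\infty}\big\|\E_{j\in[L]}\e(j\alpha)T^jf\big\|_{L^2(\mu)}=0\ \text{ for all }\alpha\in\Q.
\end{equation}
Since $\Pi_\alpha$ is a contraction for the $L^1$-norm and $\Pi_\alpha(\e(j\alpha)T^jf)=\Pi_\alpha f$, we also have
\begin{equation}\label{E:L1}
\|\Pi_\alpha f\|_{L^1(\mu)}\le\inf_{L\in\N}\big\|\E_{j\in[L]}\e(j\alpha)T^jf\big\|_{L^1(\mu)}.
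\end{equation}

\subsubsection*{Nilsystems}
Let $G$ be a second countable nilpotent Lie group, $G^0$ its identity component, and $\Gamma$ a discrete cocompact subgroup. We write $o$ for the base point of $G/\Gamma$. The translation by $b\in G$ on $G/\Gamma$, with the Haar measure, is a \emph{nilsystem}; it need not be ergodic or connected. An \emph{infinite-step nilsystem} is an inverse limit of ergodic nilsystems. We use two standard facts (see \cite[Section 2]{Le}, \cite[Chapter 11]{HK}, and \cite[Section 2]{ARS}).
\begin{itemize}
\item[(N1)] The closure of $\{b^no\colon n\in\Z\}$ is a nilmanifold $Mo\cong M/(M\cap\Gamma)$, where $M$ is a closed subgroup containing $b$. The translation by $b$ on it is minimal and uniquely ergodic.
\item[(N2)] If the nilsystem is ergodic and $G$ is generated by $G^0$ and $b$, then each eigenvalue is $\chi(b)$ for a continuous character $\chi$ of $G$ that is trivial on $\Gamma$.
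\end{itemize}

\subsubsection*{Systems of arithmetic progressions}
Let $(X,\mu,T)$ be a system and $S$ be the shift on $X^\Z$. In \cite[Definitions 3.8 and 4.2]{FH}, two $S$-invariant measures $\wt\mu$ and $\umu$ on $X^\Z$ are defined by
\begin{equation}\label{E:tilde}
\begin{split}
\int\prod_{|j|\le\ell}f_j(x_j)\,d\wt\mu(\ux)&=\E_{p\in\P}\int\prod_{|j|\le\ell}T^{pj}f_j\,d\mu,\\
\int\prod_{|j|\le\ell}f_j(x_j)\,d\umu(\ux)&=\E_{n\in\N}\int\prod_{|j|\le\ell}T^{nj}f_j\,d\mu,
\end{split}
\end{equation}
for $\ell\in\N$ and $f_j\in L^\infty(\mu)$. The limits exist by \cite[Theorems 4.1 and 4.3]{FH}. Below, trivial nilsystems and trivial Bernoulli systems are allowed.

\begin{theorem}[Frantzikinakis and Host]\label{T:FHstructure}
Let $(X,\mu,T)$ be a system.
\begin{enumerate}
\item $(X^\Z,\wt\mu,S)$ has no irrational eigenvalue, and almost all its ergodic components are isomorphic to direct products of an infinite-step nilsystem and a Bernoulli system.
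\item If $\mu=\int\mu_\omega\,d\omega$ is the ergodic decomposition, then $\wt\mu=\int\wt{\mu_\omega}\,d\omega$.
\item If $\mu$ is ergodic, then there are ergodic nilsystems $(X_j,\mu_j,T)$ such that $(X^\Z,\wt\mu,S)$ is isomorphic to the direct product of a Bernoulli system and an inverse limit of the systems $(X_j^\Z,\wt{\mu_j},S)$.
\item If $(X,\mu,T)$ is an ergodic nilsystem, then $(X^\Z,\umu,S)$ is isomorphic to a nilsystem. Also, for some $q\ge2$, the average over the primes in \eqref{E:tilde} equals the average over the positive integers coprime to $q$. In particular $\wt\mu\le q\,\umu$.
\end{enumerate}
\end{theorem}

In \cite{FH}, part (i) is Theorems 3.10 and 3.11, and part (ii) is in Section 4.5. Part (iii) combines Lemma 4.11, Corollary A.6, and Section 4.3. Part (iv) combines Proposition 4.7, Appendix B.3, and Theorem 4.4.

\begin{theorem}[{\cite[Proposition 3.12(i)]{FH}}]\label{T:FHdisjoint}
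Let $(X,\mu,T)$ be the direct product of an infinite-step nilsystem and a Bernoulli system, and let $(Y,\nu,R)$ be ergodic of zero entropy. Suppose that they have no irrational eigenvalue in common. Then $\int f(x)g(y)\,d\sigma=0$ for every joining $\sigma$, every bounded $f\perp\CK(\mu)$, and every bounded $g$.
\end{theorem}

\subsubsection*{Correlation sequences along the primes}
Let $\CN_\ell$ be the set of all sequences
$$
c(n)=\int\prod_{|j|\le\ell}T^{nj}f_j\,d\mu,
$$
where $(X,\mu,T)$ is any system and $|f_j|\le1$. If $c\in\CN_\ell$ and $q\in\N$, then $c(q\,\cdot)\in\CN_\ell$. For $W\in\N$ put $\beta_W(n):=\frac W{\phi(W)}\one_{(n,W)=1}$.

\begin{theorem}\label{T:GT}
For every $\ell\in\N$ and $\eps>0$ there exists $W\in\N$ such that
$$
\limsup_{N\to\infty}\ \sup_{c\in\CN_\ell}\big|\E_{n\in[N]}\big(\one_\P(n)\log n-\beta_W(n)\big)c(n)\big|\le\eps.
$$
\end{theorem}

This is \cite[Proposition 3.6]{FHK}, summed over the reduced classes modulo $W$. It rests on the work of Green, Tao, and Ziegler \cite{GT1,GT2,GTZ}. The bound is uniform in $c$ because it comes from \cite[Lemma 3.5]{FHK}, whose right hand side does not involve the system or the functions. We need Theorem~\ref{T:GT} only for Theorem~\ref{T:primes} and its corollary.

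\section{Overview of the proof and reduction to an ergodic statement}\label{S:overview}
In this section we state the intermediate results and deduce from them the positive results of the introduction. The intermediate results are proved in Sections~\ref{S:stat}--\ref{S:disjoint} and in the appendix. The negative results are proved in Section~\ref{S:optimal}.

\subsection{Dilation systems of bounded sequences}
Let $K$ be a compact metric space and $X:=K^\Z$. For $z\in X$ and $d\in\N$ let
$$
(Tz)(j):=z(j+1),\qquad(\tau_dz)(j):=z(dj).
$$
Then $T\tau_d=\tau_dT^d$, so $\tau_d$ sends $T$-invariant measures to $T$-invariant measures. A sequence $a\colon\Z\to K$ is a point of $X$, and $(T^n\tau_da)(j)=a(d(n+j))$.

\begin{definition}\label{D:dilation}
Let $(\Lambda_k)$ be a wide sequence of ranges and let $a_k\in X$. If $\mu$ is a limit point of the measures $\E_{(d,n)\in\Lambda_k}\delta_{T^n\tau_da_k}$, we call $\mu$ a \emph{dilation measure} and $(X,\mu,T)$ a \emph{dilation system}.
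\end{definition}

\subsection{Prime stationarity}
\begin{definition}
For a probability measure $\mu$ on $X$ let $A_P\mu:=\lE_{p\le P}\,\tau_p\mu$. We call $\mu$ \emph{prime stationary} if it is $T$-invariant and $A_P\mu\to\mu$ as $P\to\infty$.
\end{definition}

We need the entropy decrement argument in the following form.

\begin{lemma}\label{L:entropy}
For every $F\in C(X)$ we have
$$
\lim_{P\to\infty}\ \sup_\rho\ \lE_{p\le P}\Big|\int(p\one_{p\mid n}-1)\,F(\tau_pz)\,d\rho(z,n)\Big|=0,
$$
where $\rho$ runs over the probability measures on $X\times\wh\Z$ that are invariant under $(z,n)\mapsto(Tz,n+1)$.
\end{lemma}

In Section~\ref{S:stat} we exhibit two sources of prime stationary measures.

\begin{proposition}\label{P:dilation}
Every dilation measure is prime stationary.
\end{proposition}

\begin{proposition}\label{P:primeavg}
If $\kappa_k$ are $T$-invariant probability measures on $X$ and $P_k\to\infty$, then every limit point of $(A_{P_k}\kappa_k)$ is prime stationary.
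\end{proposition}

\subsection{Structure of prime stationary systems}
The next observation is the counterpart of \cite[Proposition 3.9]{FH}.

\begin{lemma}\label{L:factor}
If $\mu$ is prime stationary, then the continuous map $\pi\colon X^\Z\to X$ given by $(\pi\ux)(j):=x_j(0)$ is a factor map from $(X^\Z,\wt\mu,S)$ to $(X,\mu,T)$.
\end{lemma}

\begin{proof}
Clearly $\pi S=T\pi$. Let $F(z)=\prod_{|j|\le\ell}f_j(z(j))$ with $f_j\in C(K)$. By \eqref{E:tilde} we have $\int F\circ\pi\,d\wt\mu=\E_{p\in\P}\int F\circ\tau_p\,d\mu$. By partial summation this is also the limit of $\int F\,d(A_P\mu)$, which is $\int F\,d\mu$. Such functions $F$ span a dense subspace of $C(X)$.
\end{proof}

In Section~\ref{S:eigen} we prove:

\begin{proposition}\label{P:null}
Let $(X,\mu,T)$ be any system and $E\subset\T$ be a Lebesgue null set of irrationals. Then almost every ergodic component of $(X^\Z,\wt\mu,S)$ has no eigenvalue $\e(\alpha)$ with $\alpha\in E$.
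\end{proposition}

Theorem~\ref{T:structure} follows from Proposition~\ref{P:dilation}, Lemma~\ref{L:factor}, Theorem~\ref{T:FHstructure}(i), and Proposition~\ref{P:null}.

\subsection{Disjointness}
Given $F\in C(X)$ and $g\in C(Y)$, both bounded by $1$, and $L\in\N$, define $\Phi_L\in C(X)$ by
$$
\Phi_L(z):=\max_{y\in Y}\big|\E_{j\in[L]}F(T^jz)\,g(R^jy)\big|.
$$
Let $J$ be a finite interval of integers. Translating $J$ by $j\in[L]$ changes a sum of terms bounded by $1$ by at most $2L$. Averaging over $j$, we get for every $z\in X$
\begin{equation}\label{E:window}
\max_{y\in Y}\Big|\sum_{n\in J}F(T^nz)\,g(R^ny)\Big|\le\sum_{n\in J}\Phi_L(T^nz)+2L.
\end{equation}
In Section~\ref{S:disjoint} we prove:

\begin{proposition}\label{P:disjoint}
Let $\mu$ be prime stationary and $(Y,R)$ be admissible. Suppose that $F\perp\CK(\mu)$ or that $g$ is aperiodic. Then $\int\Phi_L\,d\mu\to0$ as $L\to\infty$.
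\end{proposition}

\subsection{Proof of Theorem~\ref{T:uniform} and of (i)$\Rightarrow$(ii) in Theorem~\ref{T:main} assuming the preceding material}
Let $(\Lambda_k)$ be wide, $a_k\in X$, and
$$
\Sigma_k:=\frac1{|\Lambda_k|}\sum_{D_k\le d\le D_k'}\max_{y\in Y}\Big|\sum_{n\colon dn\in I_k}F(T^n\tau_da_k)\,g(R^ny)\Big|.
$$
Pass to a subsequence along which $\Sigma_k$ tends to its upper limit and the measures in Definition~\ref{D:dilation} converge to some $\mu$. Apply \eqref{E:window} with $z=\tau_da_k$ and sum over $d$. The error terms add up to at most $2LH_k$, where $H_k$ is the length of $I_k$, and this is $o(|\Lambda_k|)$ by \eqref{E:size}. Hence
$$
\limsup_{k\to\infty}\Sigma_k\le\int\Phi_L\,d\mu\quad\text{for every }L\in\N.
$$
By Propositions~\ref{P:dilation} and \ref{P:disjoint}, we get $\Sigma_k\to0$ provided that $F\perp\CK(\mu)$ or $g$ is aperiodic.

For Theorem~\ref{T:main} take $K=\D$ and $F(z)=z(0)$, so that $\Sigma_k=\CC_{\Lambda_k}(a_k,g)$. By \eqref{E:aper} and \eqref{E:L1} we have $\Pi_\alpha F=0$ for every rational $\alpha$, so $F\perp\CK(\mu)$.

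For Theorem~\ref{T:uniform} take $K=\D^\ell$, regard $(a_1,\dots,a_\ell)$ as one sequence with values in $K$, and let $F(z)$ be the product over $j\in[\ell]$ of the $j$-th coordinate of $z(h_j)$. If no constant $C$ worked, then by \eqref{E:size} the counterexamples would form a wide sequence with $\limsup\Sigma_k\ge\eps$. This is impossible because $g$ is aperiodic. \qed

\subsection{Proof of Corollaries~\ref{C:Sarnak}, \ref{C:interval}, and \ref{C:modulus}}
Periodic factors can be absorbed in the weight:

\begin{lemma}\label{L:twist}
If $(Y,R)$ is admissible, then so is the map $(y,t)\mapsto(Ry,t+1)$ on $Y\times\Z/q\Z$. If $g$ is aperiodic, then so is $(y,t)\mapsto g(y)\e(rt/q)$ for every $r\in\Z$.
\end{lemma}

\begin{proof}
The product has zero entropy. An ergodic measure $\sigma$ on it has an ergodic marginal $\nu$ on $Y$, and $\sigma\le q(\nu\times m)$, where $m$ is the uniform measure. So its eigenvalues are eigenvalues of $\nu\times m$, and correspond to points of $\Spec(Y,R)+\frac1q\Z$. The second claim follows from \eqref{E:Krat}.
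\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:Sarnak}]
Extend $\blambda$ by $0$ to $\Z$. In $\Lambda((0,N],1,N)$ each $n\in[N]$ occurs $\lfloor N/n\rfloor$ times. By \cite[Theorem 1.3]{MRT}, for every $\alpha$,
$$
\lim_{L\to\infty}\limsup_{N\to\infty}\E_{n\in[N]}\big|\E_{j\in[L]}\blambda(n+j)\e(j\alpha)\big|=0.
$$
Complete multiplicativity and partial summation then give \eqref{E:aper} for $a_k=\blambda$. So Theorem~\ref{T:main} gives the first estimate for $\blambda$. By Lemma~\ref{L:twist} it also holds for the product of $\blambda$ with a periodic sequence. Now $\bmu(n)$ agrees with such a product unless $p^2\mid n$ for some $p>w$, and these $n$ contribute $O(w^{-1}N\log N)$. Letting $w\to\infty$ gives the estimate for $\bmu$. Finally, \eqref{E:FH} follows since
$\sum_{d\le N}\sum_{n\le N/d}f(n)=N\sum_{n\le N}f(n)/n+O(N)$ for $|f|\le1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:interval}]
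Every point of $\D$ is the mean of a random point of $\mathbb S$. Making such choices independently for all $j$ and all prime powers, we write $\prod_jf_j(n+h_j)$ as an average of products of the same form with $|f_j|=1$. By convexity we may therefore assume that $|f_j|=1$.

Fix an integer $w\ge2$. Let $a_j(n)$ be the value of $f_j$ at the largest divisor of $n$ that has no prime factor $\le w$, and let $a_j(n)=0$ for $n\le0$. Call a pair $(d,n)\in\Lambda((x,x+H],1,\lfloor H\rfloor)$ bad if for some $j$ either $p^w\mid n+h_j$ for some $p\le w$, or some $p>w$ divides both $d$ and $n+h_j$. The number of bad pairs is at most
\begin{multline*}
\ell\sum_{d\le H}\Big(\sum_{p\le w}\Big(\frac H{dp^w}+1\Big)+\sum_{p\mid d,\ p>w}\Big(\frac H{dp}+1\Big)\Big)\\
\ll_\ell(w2^{-w}+w^{-1})H\log H+wH+H\log\log H.
\end{multline*}
For the other pairs we have
$$
\prod_{j=1}^\ell f_j(n+h_j)=\psi(n)\prod_{j=1}^\ell\overline{a_j(d)}\ \prod_{j=1}^\ell a_j(d(n+h_j)),
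$$
where $\psi\colon\Z\to\D$ has period $q:=(w!)^w$. Expand $\psi$ in the $q$ characters of $\Z/q\Z$; the coefficients are bounded by $1$. By Lemma~\ref{L:twist} and Theorem~\ref{T:uniform}, each character contributes $o(H\log H)$, uniformly in $x$ and the $f_j$. Now let $H\to\infty$ and then $w\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:modulus}]
Fix $0\le b<Q$. Choose $r\in\Z$ such that $d\mid Qr+b$ for all $d\le N$ with $Q\nmid d$. Let $I=(-r,N-r]$ and $a(m):=\one_I(m)\blambda(Q(m+r)+b)$. For such $d$, let $0\le b_d<Q$ be the solution of $db_d\equiv b\pmod Q$. The numbers $Q(dn+r)+b$ with $dn\in I$ are the numbers $d(Qn'+b_d)$ in $(b,QN+b]$. Here $n'-n$ is constant, and $n'$ runs over an interval that differs from $[1,N/d]$ by $O(1)$ integers. A translation of $n$ is absorbed by the maximum over $y$. So Theorem~\ref{T:uniform} gives, uniformly in $Q$ and $b$,
$$
\sum_{d\le N,\ Q\nmid d}\ \max_{y\in Y}\Big|\sum_{1\le n\le N/d}\blambda(Qn+b_d)\,g(R^ny)\Big|=o(N\log N).
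$$
Average over $b$. Since $b\mapsto b_d$ is a permutation, we can then replace $b_d$ by $b$. To finish, move the sum over $d$ inside the absolute value, and note that the number of $d\le N/n$ with $Q\nmid d$ is $(1-1/Q)N/n+O(1)$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:primes} assuming the preceding material}
Suppose that there are counterexamples $P,I,a$ with $P\to\infty$; we omit the index $k$. The maximum over $y$ depends only on $r$ modulo $p$. By the Chinese remainder theorem, one value of $r$ is optimal for all $p\le P$, and after translating $a$ and $I$ we may take $r=0$.

Since $\prod_{p\le P}p\le4^P$ and $H\ge5^P$, we may shorten $I$ so that it contains exactly $M\le H$ integers, where $M$ is divisible by every $p\le P$. This changes the sum by $o(H)$. Redefine $a$ outside $I$ so that it has period $M$. Let $\rho$ be the distribution of $(T^ma,m)$ when $m\in\wh\Z$ is Haar distributed, and let $\kappa$ be its marginal on $X=\D^\Z$. Take $F(z)=z(0)$. By \eqref{E:window} and the relation $T^n\tau_p=\tau_pT^{pn}$, the sum is at most
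$$
\sum_{p\le P}\ \sum_{m\in I,\ p\mid m}\Phi_L(\tau_pT^ma)+2LP=Ms_P\,\lE_{p\le P}\int p\one_{p\mid m}\Phi_L(\tau_pz)\,d\rho(z,m)+2LP.
$$
By Lemma~\ref{L:entropy}, for fixed $L$ this is at most $Hs_P\big(\int\Phi_L\,d(A_P\kappa)+o(1)\big)$. Along a subsequence $A_P\kappa$ converges to a measure $\mu$, and we obtain $\int\Phi_L\,d\mu\ge\eps$ for every $L$. This contradicts Propositions~\ref{P:primeavg} and \ref{P:disjoint}. \qed

\begin{proof}[Proof of Corollary~\ref{C:Katai}]
Write $v(n)=g(R^ny)$. By the Cauchy--Schwarz inequality it suffices to bound
$$
\Theta:=\lE_{n\in[N]}\big|\lE_{p\le P}\,c_p\,v(pn)\big|^2
$$
uniformly in $y$ and in $c_p\in\mathbb S$. Put
$$
G(m):=\frac1{s_P}\sum_{p\le P,\ p\mid m}\overline{c_p}\,v(m/p),\qquad V(m):=\frac1{s_P}\sum_{p\le P,\ p\mid m}1.
$$
Expand $|G(m)|^2$, and substitute $m=pp'n$ in the term of two distinct primes $p,p'$. This gives $\lE_{m\in[N]}|G(m)|^2=\Theta+O(1/s_P)+o(1)$ as $N\to\infty$. In the same way $\lE_{m\in[N]}(V(m)-1)^2\le1/s_P+o(1)$.

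Let $\eps>0$ and let $P$ be large. Apply Theorem~\ref{T:primes} to $I=(0,H]$ and a sequence $a$ with $aG=|G|$. We get $\E_{m\in[H]}|G(m)|\le\eps$ for all $H\ge5^P$, and hence $\lE_{m\in[N]}|G(m)|\le\eps+o(1)$. Since $|G|\le V$, separating the cases $V\le2$ and $V>2$ gives $|G|^2\le2|G|+4(V-1)^2$. Therefore $\Theta\le2\eps+O(1/s_P)+o(1)$, and all error terms are uniform in $y$ and $(c_p)$.
\end{proof}

\section{Prime stationarity of averages over dilations}\label{S:stat}

\subsection{Proof of Proposition~\ref{P:dilation}}
We keep track of the divisibility of both $n$ and $d$. Passing to a subsequence, we assume that the measures
$$
\E_{(d,n)\in\Lambda_k}\delta_{(T^n\tau_da_k,\,n,\,d)}
$$
converge to a measure $\rho$ on $X\times\wh\Z\times\wh\Z$ with first marginal $\mu$. By \eqref{E:size}, sets of $O(H_k)$ pairs have no effect on the limit.

The map $(d,n)\mapsto(d,n+1)$ changes $\Lambda_k$ by at most two pairs for each $d$. Hence $\rho$ is invariant under $(z,n,d)\mapsto(Tz,n+1,d)$, and $\mu$ is $T$-invariant. For fixed $q$ and $r$, the number of pairs in $\Lambda_k$ with $d\equiv r\pmod q$ is $q^{-1}H_k\log(D_k'/D_k)+O(H_k)$. Hence the third marginal of $\rho$ is the Haar measure.

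Fix $p$. The map $(d,pn)\mapsto(pd,n)$ is a bijection from $\{(d,m)\in\Lambda_k\colon p\mid m\}$ onto
$$
\{(pd,n)\colon D_k\le d\le D_k',\ pdn\in I_k\}.
$$
The pairs of $\Lambda_k$ whose first coordinate is divisible by $p$ are described in the same way, with $D_k/p\le d\le D_k'/p$. So these two sets differ by at most
$$
\sum_{d\in[D_k/p,D_k)\,\cup\,(D_k'/p,D_k']}\Big(\frac{H_k}{pd}+1\Big)=O_p(H_k)
$$
pairs. Since $\tau_pT^{pn}\tau_da_k=T^n\tau_{pd}a_k$, we deduce that for every $F\in C(X)$
\begin{equation}\label{E:swap}
\int\one_{p\mid n}\,F(\tau_pz)\,d\rho=\int\one_{p\mid d}\,F(z)\,d\rho.
\end{equation}
Consequently $\int F\circ\tau_p\,d\mu-\int F\,d\mu=\Delta'_p-\Delta_p$, where
$$
\Delta_p:=\int(p\one_{p\mid n}-1)F(\tau_pz)\,d\rho,\qquad\Delta_p':=\int(p\one_{p\mid d}-1)F(z)\,d\rho.
$$
Lemma~\ref{L:entropy} gives $\lE_{p\le P}|\Delta_p|\to0$. The functions $p\one_{p\mid d}-1$ are pairwise orthogonal in $L^2(\rho)$ and have squared norm $p-1$. By Bessel's inequality $\sum_p|\Delta_p'|^2/p\le\|F\|_\infty^2$, so $\lE_{p\le P}|\Delta_p'|\le\|F\|_\infty s_P^{-1/2}\to0$. Thus $A_P\mu\to\mu$. \qed

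\subsection{Proof of Proposition~\ref{P:primeavg}}
In this proof $q$ also denotes a prime. We claim that for every $\ell\in\N$
\begin{equation}\label{E:idem}
\lim_{Q\to\infty}\ \limsup_{P\to\infty}\ \sup_{c\in\CN_\ell}\big|\lE_{q\le Q}\lE_{p\le P}\,c(pq)-\lE_{p\le P}\,c(p)\big|=0.
\end{equation}
Let $\eps>0$, take $W$ from Theorem~\ref{T:GT}, and put
$$
B_P(c):=\frac1{s_P}\sum_{2\le n\le P}\frac{\beta_W(n)\,c(n)}{n\log n}.
$$
Below, $o(1)$ refers to $P\to\infty$ with $W$ and $Q$ fixed, and is uniform in $c\in\CN_\ell$. Partial summation in Theorem~\ref{T:GT} gives
\begin{equation}\label{E:BP}
\big|\lE_{p\le P}\,c(p)-B_P(c)\big|\le\eps+o(1),
\end{equation}
and the same holds for $c(q\,\cdot)$. If $q\nmid W$, then $\beta_W(qn)=\beta_W(n)$. As $\log(qn)/\log n\to1$, a change of variables gives $B_P(c(q\,\cdot))=B_P(q\one_{q\Z}\,c)+o(1)$. Therefore
$$
\lE_{q\le Q}B_P(c(q\,\cdot))-B_P(c)=B_P(\theta c)+O_W(1/s_Q)+o(1),
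$$
where $\theta(n):=\lE_{q\le Q}\one_{q\nmid W}(q\one_{q\mid n}-1)$. The sequence $\theta$ has a period coprime to $W$, so $B_P(|\theta|)$ converges to the mean of $|\theta|$. By orthogonality this mean is at most $s_Q^{-1/2}$. Together with \eqref{E:BP}, this bounds the upper limit over $P$ in \eqref{E:idem} by $2\eps+s_Q^{-1/2}+O_W(1/s_Q)$. The claim follows.

Now suppose that $A_{P_k}\kappa_k\to\mu$. Then $\mu$ is $T$-invariant, and $A_QA_{P_k}\kappa_k\to A_Q\mu$ for every $Q$. Let $F(z)=\prod_{|j|\le\ell}f_j(z(j))$ with $f_j\in C(K)$ bounded by $1$. The sequences $c_k(n):=\int F\circ\tau_n\,d\kappa_k$ belong to $\CN_\ell$, so \eqref{E:idem} gives $\int F\,d(A_Q\mu)\to\int F\,d\mu$ as $Q\to\infty$. By density, $A_Q\mu\to\mu$. \qed

\section{Eigenvalues of systems of arithmetic progressions}\label{S:eigen}
This section contains the proof of Proposition~\ref{P:null}. We may assume that $E$ is a Borel set. We say that a system \emph{avoids} $E$ if almost every ergodic component has no eigenvalue $\e(\alpha)$ with $\alpha\in E$.\footnote{In a topological model, the pairs $(\nu,\alpha)$ such that $\e(\alpha)$ is an eigenvalue of the ergodic measure $\nu$ form a Borel set, by the mean ergodic theorem. So the set of components in question is measurable.}

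\subsection{The case of a nilsystem}
\begin{lemma}\label{L:nil}
For every nilsystem, ergodic or not, there is a countable set $C\subset\T$ such that the system avoids every Borel null set $E\subset\T\setminus C$.
\end{lemma}

\begin{proof}
Let the system be the translation by $b$ on $G/\Gamma$. For $u\in G$ put $b_u:=u^{-1}bu$. Translation by $u^{-1}$ identifies the closed orbit of $uo$ under $b$ with the closed orbit $Z_u$ of $o$ under $b_u$. These uniquely ergodic systems are the ergodic components. So we have to show that, for Haar almost every $u\in G$, the system $(Z_u,b_u)$ has no eigenvalue $\e(\alpha)$ with $\alpha\in E$.

We first describe the eigenvalues by countably many formulas. By (N1), $Z_u=Mo$ for a closed subgroup $M$ containing $b_u$. Let $q$ be the number of connected components of $Z_u$. They are cyclically permuted by $b_u$, and $b_u^q$ acts ergodically on the component $M^0o$. In particular $b_u^q\in M^0\gamma$ for some $\gamma\in\Gamma$. The group $M'$ generated by $M^0$ and $b_u^q$ is also generated by $M^0$ and $\gamma$. It is open in $M$, hence closed in $G$, and $M'o=M^0o$. If $\e(\alpha)$ is an eigenvalue of $(Z_u,b_u)$, then $\e(q\alpha)$ is an eigenvalue of $(M'o,b_u^q)$. By (N2),
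\begin{equation}\label{E:formula}
u^{-1}b^qu\in M'\quad\text{and}\quad\e(q\alpha)=\chi(u^{-1}b^qu)
\end{equation}
for a character $\chi$ of $M'$ that is trivial on $M'\cap\Gamma$.

Only countably many triples $(q,M',\chi)$ occur as $u$ and $\alpha$ vary. Indeed, let $\wt\Gamma$ be the preimage of $\Gamma\cap G^0$ in the universal cover of $G^0$. Since $M^0o$ is compact, $\wt\Gamma$ meets the connected subgroup covering $M^0$ in a lattice. By Malcev's theorem the Lie algebra of $M^0$ is then spanned by the logarithms of finitely many elements of the countable group $\wt\Gamma$. So there are countably many possibilities for $M^0$, and hence for $M'$. Finally, $M'\cap\Gamma$ is cocompact in $M'$, so there are countably many possibilities for $\chi$.

Fix one triple, and let $V:=\{u\in G\colon u^{-1}b^qu\in M'\}$. A closed subgroup is a real analytic submanifold, so $V$ is locally the common zero set of finitely many real analytic functions. On a connected open set, such a zero set is either everything or a null set. Hence $V$ differs from its interior by a null set. On each of the countably many connected components of the interior, the map $u\mapsto\chi(u^{-1}b^qu)$ is real analytic. Either it is constant, or it is a submersion outside a closed null set. In the second case, preimages of null subsets of $\mathbb S$ are null.

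Let $C$ be the set of all $\alpha$ such that, for some triple, $\e(q\alpha)$ is one of the constants arising in the first case. It is countable. If $E$ is null and disjoint from $C$, then for each triple the set $\{\e(q\alpha)\colon\alpha\in E\}$ is null and contains none of these constants. So the set of $u$ that satisfy \eqref{E:formula} for some triple and some $\alpha\in E$ is null.
\end{proof}

\subsection{General systems - Proof of Proposition~\ref{P:null}}
We use the following permanence properties.
\begin{itemize}
\item If $\theta$ avoids $E$ and $\theta'\ll\theta$ is invariant, then $\theta'$ avoids $E$. An integral of invariant measures that avoid $E$ avoids $E$. Both facts follow from the uniqueness of the ergodic decomposition.
\item If a system avoids $E$, so does its product with a Bernoulli system. Indeed, the product of an ergodic system with a weakly mixing one is ergodic and has no new eigenvalues.
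\item An inverse limit of systems that avoid $E$ avoids $E$. Indeed, its ergodic components are inverse limits of ergodic components of these systems, and an eigenfunction has a non-zero conditional expectation on one of them.
\item If $\e(\alpha)$ is not an eigenvalue of a system, then the system avoids $\{\alpha\}$. To see this, apply the mean ergodic theorem to a countable dense set of continuous functions in a topological model.
\end{itemize}
By the first three properties and Theorem~\ref{T:FHstructure}(ii) and (iii), we may assume that $(X,\mu,T)$ is an ergodic nilsystem. By Theorem~\ref{T:FHstructure}(iv), $(X^\Z,\umu,S)$ is then isomorphic to a nilsystem and $\wt\mu\ll\umu$. Lemma~\ref{L:nil} provides a countable set $C$ such that $\umu$, and hence $\wt\mu$, avoids $E\setminus C$. The set $E\cap C$ consists of countably many irrationals, so $\wt\mu$ avoids it by Theorem~\ref{T:FHstructure}(i) and the last property. \qed

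\section{Disjointness result}\label{S:disjoint}
We prove Proposition~\ref{P:disjoint}. Suppose that $\int\Phi_L\,d\mu\ge2\eps>0$ for infinitely many $L$. Let $\pi$ be as in Lemma~\ref{L:factor} and put $\wt F:=F\circ\pi$. For each such $L$, compactness gives Borel maps $y_L\colon X^\Z\to Y$ and $u_L\colon X^\Z\to\mathbb S$, taking finitely many values, such that
$$
\operatorname{Re}\Big(u_L(\ux)\,\E_{j\in[L]}\wt F(S^j\ux)\,g(R^jy_L(\ux))\Big)\ge\Phi_L(\pi\ux)-\eps\quad\text{for all }\ux.
$$
Let $\sigma$ be a limit point of the measures
$$
\E_{j\in[L]}\int\delta_{(S^j\ux,\,R^jy_L(\ux),\,u_L(\ux))}\,d\wt\mu(\ux)
$$
on $X^\Z\times Y\times\mathbb S$. It is invariant under $S\times R\times\id$, its first marginal is $\wt\mu$, and
\begin{equation}\label{E:positive}
\operatorname{Re}\int u\,\wt F(\ux)\,g(y)\,d\sigma\ge\eps.
\end{equation}

Let $\sigma=\int\sigma_\omega\,d\omega$ be the ergodic decomposition, and let $\theta_\omega$ and $\nu_\omega$ be the marginals of $\sigma_\omega$ on $X^\Z$ and $Y$. They are ergodic, and $u$ is constant $\sigma_\omega$-almost everywhere. Since $\wt\mu=\int\theta_\omega\,d\omega$, the measures $\theta_\omega$ are distributed as the ergodic components of $\wt\mu$.

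By the variational principle $\nu_\omega$ has zero entropy. Its irrational eigenvalues correspond to points of the null set $E:=\Spec(Y,R)\setminus(\Q/\Z)$, which does not depend on $\omega$. By Proposition~\ref{P:null}, for almost every $\omega$ the measures $\theta_\omega$ and $\nu_\omega$ have no irrational eigenvalue in common. Let $F_\omega$ be the projection of $\wt F$ on $\CK(\theta_\omega)$; it is bounded, being a conditional expectation. By Theorem~\ref{T:FHstructure}(i), we may apply Theorem~\ref{T:FHdisjoint} to $\wt F-F_\omega$, and we get for almost every $\omega$
\begin{equation}\label{E:ratpart}
\int\wt F(\ux)\,g(y)\,d\sigma_\omega=\int F_\omega(\ux)\,g(y)\,d\sigma_\omega.
\end{equation}

Suppose that $F\perp\CK(\mu)$. For every $\alpha\in\Q$, \eqref{E:Krat} gives
$$
\int\big\|\E_{j\in[L]}\e(j\alpha)S^j\wt F\big\|^2_{L^2(\theta_\omega)}\,d\omega=\big\|\E_{j\in[L]}\e(j\alpha)T^jF\big\|_{L^2(\mu)}^2\to0.
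$$
By the mean ergodic theorem and bounded convergence, $F_\omega=0$ for almost every $\omega$.

Suppose instead that $g$ is aperiodic. If $f\in L^2(\theta_\omega)$ satisfies $Sf=\e(\alpha)f$ with $\alpha\in\Q$, then by invariance and \eqref{E:Krat}
$$
\int f(\ux)g(y)\,d\sigma_\omega=\int f(\ux)\,\E_{j\in[L]}\e(j\alpha)g(R^jy)\,d\sigma_\omega\to0.
$$
So this integral vanishes, and these functions $f$ span a dense subspace of $\CK(\theta_\omega)$.

In both cases \eqref{E:ratpart} is zero for almost every $\omega$. This contradicts \eqref{E:positive}. \qed

\section{Optimality and proof of Theorem~\ref{T:Cesaro}}\label{S:optimal}

\subsection{Proof of (ii)$\Rightarrow$(i) in Theorem~\ref{T:main}}
Suppose that $(Y,R)$ is not admissible. We show that (ii) fails for every wide sequence $(\Lambda_k)$. We write $\mathbf E$ for expectation. We first find $g\in C(Y)$ with $|g|\le1$, a constant $c>0$, and a random sequence $a\colon\Z\to\D$ such that
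\begin{gather}
\mathbf E\,a(m)\overline{a(m')}=0\quad\text{for }m\ne m',\label{E:r1}\\
\mathbf E\max_{y\in Y}\Big|\sum_{n\in J}a(dn)\,g(R^ny)\Big|\ge c|J|\label{E:r2}
\end{gather}
for every $d\in\N$ and every finite interval of integers $J$.

Suppose that the topological entropy is positive. Then some ergodic measure $\nu$ has positive entropy. By Sinai's factor theorem there is a non-zero function $\varphi\in L^\infty(\nu)$, of mean zero and with values in $[-1,1]$, such that the functions $R^n\varphi$, $n\in\Z$, are independent. Choose $g$ with $c:=|\int\varphi g\,d\nu|>0$, and let the $a(m)$ be independent copies of $\varphi$. Then \eqref{E:r1} holds. Moreover, $(a(dn))_n$ is distributed as $(\varphi(R^ny'))_n$ with $y'$ chosen according to $\nu$, and taking $y=y'$ gives \eqref{E:r2}.

Suppose that $\Spec(Y,R)$ is not null. For $g\in C(Y)$ consider the Borel function
$$
\kappa_g(\alpha):=\inf_{L\in\N}\max_{y\in Y}\big|\E_{n\in[L]}\e(-n\alpha)g(R^ny)\big|.
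$$
If $f$ is an eigenfunction of modulus $1$ of an ergodic measure $\nu$, with eigenvalue $\e(\alpha)$, then integrating against $\bar f$ gives $\kappa_g(\alpha)\ge|\int g\bar f\,d\nu|$. So the sets $\{\kappa_g>0\}$ cover $\Spec(Y,R)$ as $g$ runs over a countable dense subset of the unit ball of $C(Y)$. Hence $c:=\int_\T\kappa_g>0$ for some $g$. Let $a(m):=\e(-m\theta)$ with $\theta$ uniform in $\T$. Then \eqref{E:r1} is clear, and \eqref{E:r2} holds because $d\theta$ is uniform.

It remains to select realizations. Let $(\alpha_i)_{i\ge1}$ enumerate $\Q$, and put
$$
U_k(i,L):=\E_{(d,n)\in\Lambda_k}\big|\E_{j\in[L]}a(d(n+j))\e(j\alpha_i)\big|,\qquad V_k:=\sum_{i,l\ge1}2^{l-i}\,U_k(i,16^l).
$$
By \eqref{E:r1}, $\mathbf E\,U_k(i,L)\le L^{-1/2}$, so $\mathbf E\,V_k\le1$. By \eqref{E:r2}, $\mathbf E\,\CC_{\Lambda_k}(a,g)\ge c$. Thus some realization $a_k$ satisfies $\CC_{\Lambda_k}(a_k,g)-\frac c2V_k\ge\frac c2$. For it we have $\CC_{\Lambda_k}(a_k,g)\ge c/2$ and $V_k\le2/c$. The last bound gives $U_k(i,16^l)\le2^{i-l+1}/c$ for all $i,l,k$, so the $a_k$ are aperiodic along $(\Lambda_k)$. \qed

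\subsection{Proof of Theorem~\ref{T:Cesaro}}
Let $Z$ be a compact quotient $\mathrm{SL}_2(\R)/\Gamma$ by a lattice, and let
$$
u_t=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad v_s=\begin{pmatrix}s^{1/2}&0\\0&s^{-1/2}\end{pmatrix},\qquad\text{so that}\quad u_{st}=v_su_tv_s^{-1}.
$$
The horocycle flow $(u_t)$ on $Z$ is mixing, has zero entropy, and is uniquely ergodic \cite{Fu}. As the flow is mixing, the map $u_1$ is uniquely ergodic too. Fix $z_0\in Z$ and a continuous $\varphi\colon Z\to[-1,1]$ with $\int\varphi=0$ and $c:=\int\varphi^2>0$. Fix $\eta\in(0,1)$ such that
\begin{equation}\label{E:geodesic}
|\varphi(v_sz)-\varphi(z)|\le c/2\quad\text{for }z\in Z\text{ and }(1+\eta)^{-1}\le s\le1.
\end{equation}

\subsubsection*{The sequence}
For $k\ge2$ let $G_k\colon\R\to[-1,1]$ be the function of period $k$ with
$$
G_k(t):=\min(1,t,k-t)\,\varphi(u_tz_0),\quad0\le t\le k.
$$
These functions are uniformly equicontinuous. By recurrence of linear flows on tori, we can choose real numbers $N_k\ge k^3$ such that $\log N_{k+1}\ge\log N_k+2k+1$ and
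$$
\dist(N_k\log d,\,k\Z)\le1/k\quad\text{for all }d\in[k].
$$
Let $b(n):=0$ for $n\le0$, and for $n\ge1$ let
$$
b(n):=\sum_{k\ge2}\max\Big(0,\,1-\frac{|\log(n/N_k)|}k\Big)\,G_k(N_k\log n).
$$
For each $n$ at most one term is non-zero, so $|b|\le1$. For fixed $d$, replacing $n$ by $dn$ changes the $k$-th term by a quantity that tends to $0$ as $k\to\infty$, uniformly in $n$. This proves (i).

\subsubsection*{The weight}
Let $J_k$ be the set of integers in $(N_k,(1+\eta)N_k]$. Split it into the maximal intervals $B$ on which $\lfloor k^{-1}N_k\log n\rfloor$ is constant. The derivative of $N_k\log n$ lies in $[1/2,1]$ there. So each block $B$ has length $O(k)$, and all blocks but the first and the last have length at least $k-1$.

Let $n_B$ be the first element of $B$, let $s_B:=N_k/n_B$, and let $t_B\in[0,k)$ be the residue of $N_k\log n_B$ modulo $k$. For $n\in B$, the residue of $N_k\log n$ is $t_B+s_B(n-n_B)+O(k^2/N_k)$. Define
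$$
y(n):=u_{n-n_B}\,v_{s_B}^{-1}\,u_{t_B}z_0,\quad n\in B.
$$
Then, for all but $O(1)$ elements $n$ of each block, and uniformly as $k\to\infty$,
\begin{equation}\label{E:shadow}
b(n)=\varphi(u_{s_B(n-n_B)}u_{t_B}z_0)+o(1)=\varphi(v_{s_B}y(n))+o(1).
\end{equation}
Extend $y$ to $\Z$ so that $y(n)=u_1y(n-1)$ whenever $n$ is not the first element of a block. These first elements form a set of upper Banach density zero.

Let $R$ be the shift on $Z^\Z$ and let $Y$ be the orbit closure of $y$. The continuous function $y'\mapsto\dist(y'(0),u_1y'(-1))$ has averages tending to $0$ uniformly along the orbit of $y$, and hence on $Y$. So every invariant measure on $Y$ is carried by the genuine orbits of $u_1$. It follows that $(Y,R)$ is uniquely ergodic and measure theoretically isomorphic to $(Z,u_1)$. In particular its measure is mixing and its topological entropy is zero. The function $g(y'):=\varphi(y'(0))$ has mean zero.

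\subsubsection*{The correlation}
By \eqref{E:geodesic}, \eqref{E:shadow}, and unique ergodicity,
\begin{equation}\label{E:corr}
\E_{n\in J_k}b(n)\,g(R^ny)\ge\E_{n\in J_k}g(R^ny)^2-\frac c2-o(1)=\frac c2-o(1).
\end{equation}
Since $|J_k|\sim\eta N_k$, this proves (ii).

For (iii), fix $D$ and put $\delta:=c\eta/24$ and $I:=(DN_k,(1+\eta)DN_k]$, so that $H=\eta DN_k$. If $D\le d\le(1+\delta)D$, then $\{n\colon dn\in I\}$ differs from $J_k$ by at most $3\delta N_k+2$ integers. By (i) and \eqref{E:corr}, for large $k$ each of these values of $d$ satisfies
$$
\sum_{n\colon dn\in I}b(dn)\,g(R^ny)\ge c\eta N_k/4.
$$
There are more than $\delta D$ of them, so they contribute at least $c\delta H/4$ in total. Since $|\Lambda(I,D,2D)|=O(H)$ by \eqref{E:size}, this proves (iii). \qed

\appendix

\section{The entropy decrement argument}
We prove Lemma~\ref{L:entropy}, following the method of \cite{T1,TT}. We write $\mathbb H$ and $\mathbb I$ for entropy and mutual information with respect to $\rho$, and
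$$
\Delta_p:=\int(p\one_{p\mid n}-1)F(\tau_pz)\,d\rho.
$$
By invariance, $n$ is Haar distributed. So the residues of $n$ modulo distinct primes are independent and uniform, and $|\Delta_p|\le2\|F\|_\infty$. By linearity and uniform approximation, we may therefore replace $F$ by a function with values in $[-1,1]$ that depends only on $(\xi(z(j)))_{|j|\le\ell}$, where $\xi$ is a Borel map from $K$ to a finite set $A$. We show that then
\begin{equation}\label{E:summable}
\sum_p\frac{\Delta_p^2}p\le4(2\ell+1)\log|A|,
\end{equation}
which implies the lemma by the Cauchy--Schwarz inequality.

For $i\ge0$ put
$$
N_i:=(2\ell+1)2^i,\quad B_i:=(\xi(z(j)))_{j\in[N_i]},\quad V_i:=(n\bmod p)_{p\le2^i},\quad h_i:=\frac{\mathbb H(B_i\mid V_i)}{N_i}.
$$
Then $0\le h_i\le\log|A|$. The block $B_i$ consists of $B_{i-1}$ and a translate of it, and the partition defined by $V_{i-1}$ is invariant. Hence $\mathbb H(B_i\mid V_{i-1})\le N_ih_{i-1}$, that is,
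$$
\mathbb I(B_i;V_i\mid V_{i-1})\le N_i(h_{i-1}-h_i).
$$
On the other hand, independence of the residues and subadditivity of entropy give
$$
\mathbb I(B_i;V_i\mid V_{i-1})=\mathbb H(V_i\mid V_{i-1})-\mathbb H(V_i\mid B_i,V_{i-1})\ge\sum_{2^{i-1}<p\le2^i}\mathbb I(B_i;n\bmod p).
$$

Let $2^{i-1}<p\le2^i$. By invariance,
$$
\Delta_p=\sum_{t=\ell p+1}^{(\ell+1)p}\int\Big(\one_{p\mid n+t}-\frac1p\Big)F(\tau_pT^tz)\,d\rho.
$$
Each $F(\tau_pT^tz)$ in this sum is a function of $B_i$. For $r\in\Z/p\Z$ let $G(B_i,r)$ be the one with $t\equiv-r\pmod p$. Then $\Delta_p$ is the integral of $G$ against the joint distribution of $(B_i,n\bmod p)$, minus its integral against the product of the marginals. Since $|G|\le1$, Pinsker's inequality gives $\Delta_p^2\le2\,\mathbb I(B_i;n\bmod p)$. Therefore
$$
\sum_{2^{i-1}<p\le2^i}\frac{\Delta_p^2}p\le2^{2-i}N_i(h_{i-1}-h_i)=4(2\ell+1)(h_{i-1}-h_i).
$$
Summing over $i\ge1$ gives \eqref{E:summable}. \qed

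\end{document}
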